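# Analyticity of nonlocal free boundaries and nonlocal minimal surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $C^{1,\alpha}$ free boundaries in the nonlocal one-phase problem are $C^\infty$ when the kernel is smooth, and real analytic when it is analytic. This covers $(-\Delta)^s$ for all $s\in(0,1)$. We also prove that nonlocal minimal surfaces are analytic at regular points, as are the free boundaries of obstacle problems for stable operators with analytic kernels. The proofs build on the Abels–Grubb treatment of nonsmooth coordinate changes, with the coordinate change taken as the unknown.

## 1. Introduction

Let $\star\in\{\infty,\omega\}$, where $C^\omega$ means real analytic. Let $n\ge2$, $0<s<1$, and

$$Lu(x)=\mathrm{p.v.}\int_{\mathbb R^n}(u(x)-u(y))K(y-x)\,dy,$$

where $K\in C^\star(\mathbb R^n\setminus\{0\})$ is positive, even and homogeneous of degree $-n-2s$. Put $L^1_{2s}=L^1((1+|y|)^{-n-2s}dy)$. Equations involving $L$ are understood in the sense of distributions.

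For an open set $\Omega$, let $d=\operatorname{dist}(\cdot,\mathbb R^n\setminus\Omega)$ and let $\nu$ be the inner unit normal. We say that $\partial\Omega$ is $C^{1,\alpha}$ if $\Omega$ is locally, after a rotation, the region above a $C^{1,\alpha}$ graph.

### Previous results

**The one-phase problem** was introduced by Caffarelli, Roquejoffre and Sire [CRSi]. Flat free boundaries are $C^{1,\alpha}$. This was shown in [DR] for $\sqrt{-\Delta}$, in [DSS] for $(-\Delta)^s$, and in [RW1] for general $L$. For $\sqrt{-\Delta}$, De Silva and Savin [DS] proved that they are $C^\infty$.

For the other operators, the best result is that $C^{2,\alpha}$ free boundaries are $C^\infty$, due to Barrios, Ros-Oton and Weidner [BRW]. They identify $C^{1,\alpha}\Rightarrow C^{2,\alpha}$ as the remaining step of the theory, and announce future work on it. I know of no available proof of that step, and of no analyticity theorem for any $s$.

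**Nonlocal minimal surfaces** were introduced by Caffarelli, Roquejoffre and Savin [CRSa]. Barrios, Figalli and Valdinoci [BFV] proved that they are $C^\infty$ at regular points; see also [Fa] for prescribed curvature. Gevrey regularity [AFV] and analyticity [Bl] are known for certain linear and semilinear nonlocal equations. These results do not cover the minimal surface equation, which is quasilinear.

**In the obstacle problem**, the free boundary is $C^{1,\alpha}$ near regular points [CRSe], and $C^\infty$ for smooth data [JN, KRS, AR]. Koch, Rüland and Shi [KRS] proved analyticity for $(-\Delta)^s$ using the extension problem, which is not available for general $L$.

### New results

**Theorem 1.** Let $f\in C^\star(B_1\times\mathbb R)$ and $0<h\in C^\star(B_1\times S^{n-1})$. Let $u\in C(B_1)\cap L^1_{2s}$ satisfy

$$Lu=f(x,u)\ \text{ in }\Omega\cap B_1,\qquad u=0\ \text{ in }B_1\setminus\Omega,\tag{1.1}$$

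$$u/d^s=h(x,\nu)\ \text{ on }\partial\Omega\cap B_1.\tag{1.2}$$

If $\partial\Omega\cap B_1$ is $C^{1,\alpha_0}$ for some $\alpha_0>0$, then it is of class $C^\star$.

Minimizers of the nonlocal Alt–Caffarelli functional satisfy these hypotheses near regular points [RW1], with $f=0$ and

$$h(\nu)=c_{n,s}\Big(\int_{S^{n-1}}K(\theta)|\theta\cdot\nu|^{2s}d\theta\Big)^{-1/2}.$$

This $h$ is $C^\star$: for $\nu=Oe_n$ with $O\in SO(n)$, the integral equals $\int K(O\theta)|\theta_n|^{2s}d\theta$. Combining Theorem 1 with [RW1, Theorems 1.1, 1.3, 1.4] shows that *the free boundary of a minimizer is $C^\star$ on an open dense subset, and everywhere if $n=2$.*

**Theorem 2.** Let $K$ be analytic and $f\in C^\omega(B_1)$. Let $\partial\Omega\cap B_1$ be $C^{1,\alpha_0}$ and contain $0$. Suppose that $v\in C^1(B_1)\cap L^1_{2s}$ satisfies

$$Lv=f\ \text{ in }\Omega\cap B_1,\qquad v=0\ \text{ in }B_1\setminus\Omega,\qquad \limsup_{x\to0}|x|^{-1-s}v(x)>0.$$

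Then $\partial\Omega$ is analytic near $0$.

This applies to $v=u-\varphi$ at regular points, in the sense of [CRSe], of the obstacle problem $\min\{Lu,u-\varphi\}=0$, whenever $\varphi$ is analytic near the point (see Section 7).

**Theorem 3.** Let $n\ge1$ and $0<\sigma<1$. Let $J\in C^\omega(\mathbb R^{n+1}\setminus\{0\})$ be positive, even and homogeneous of degree $-n-1-\sigma$. Let $E\subset\mathbb R^{n+1}$ be a measurable set which, near $0\in\partial E$, is the subgraph of a $C^{1,\beta}$ function with $\beta>\sigma$. Suppose that

$$\mathcal H_E(\xi):=\mathrm{p.v.}\int(1_{E^c}-1_E)(\eta)\,J(\eta-\xi)\,d\eta=f(\xi)$$

for $\xi\in\partial E$ near $0$, where $f$ is analytic near $0$. Then $\partial E$ is analytic near $0$.

In particular, by [CRSa, BFV], *the regular part of the boundary of a minimizer of the fractional perimeter is analytic*, for arbitrary exterior data.

### Method

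Abels and Grubb [AG, Section 6] flatten a $C^{1+\tau}$ boundary, $\tau>2s$, and keep the transformed operator in $(x,y)$-form. Evenness survives the change of variables and gives the transmission condition. The transformed operator therefore acts between fixed spaces on the half-space. After rescaling, it is close to the flat operator in norm.

We apply this idea to the coordinate change defined by the solution itself, the hodograph transform of Kinderlehrer and Nirenberg [KN]. We need arbitrarily small $\tau>0$, and analytic dependence on the coordinate change. Proposition 5 provides both.

We then conclude by Angenent's parameter trick [An], localized as in [EPS, KRS]. The linearized problem was identified in [RW1], and closely related estimates appear in [RW2]. We prove the estimate we need by Simon's scaling method [Si].

### Facts used

**(F1) Interior estimates** ([RS1, Theorem 1.1], [FR, Chapter 2], localized using (F4); valid for $n\ge1$). Let $U'\Subset U$ be balls, and let $\kappa>0$ with $\kappa,\kappa+2s\notin\mathbb N$. Whenever the right side is finite,

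$$\|g\|_{C^{2s+\kappa}(U')}\le C\big(\|Lg\|_{C^\kappa(U)}+\|g\|_{L^\infty(U)}+\|g\|_{L^1_{2s}}\big).$$

The same holds with $C^s(U')$ on the left and $\|Lg\|_{L^\infty(U)}$ on the right.

**(F2) Boundary regularity** ([RS2, Theorem 1.2]). Let $\partial\Omega\cap B_1$ be $C^{1,\alpha_0}$ with $\alpha_0<s$. Let $u\in C(B_1)\cap L^1_{2s}$ vanish in $B_1\setminus\Omega$, with $Lu$ bounded in $\Omega\cap B_1$. Then $u/d^s\in C^{\alpha_0}(\overline\Omega\cap B_{1/2})$.

**(F3) Explicit solutions** ([RS1], [FR]). We have $L(x\cdot e)_+^s=0$ in $\{x\cdot e>0\}$, and hence $L(x_n)_+^{s-1}=0$ in $\{x_n>0\}$. Also, $L(1-|x|^2)_+^s$ is constant in $B_1$.

**(F4) Tails.** If $g\in L^1_{2s}$ vanishes in $U$, then $Lg\in C^\star(U)$ and $\|Lg\|_{C^k(U')}\le C_k\|g\|_{L^1_{2s}}$. This follows by differentiating under the integral. In the analytic case one uses $|D^kK(z)|\le C^{k+1}k!\,|z|^{-n-2s-k}$.

A map between Banach spaces is analytic if it is smooth and satisfies $\|D^kG\|\le C^{k+1}k!$ locally uniformly.

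## 2. Analytic dependence on a nonsmooth coordinate change

Fix $\beta$ with $\max(0,2s-1)<\beta<\min(1,2s)$, and put $\kappa=1+\beta-2s\in(0,1)$. We may assume $\alpha_0<\min(s,\beta)$. Put $\alpha=s\alpha_0$.

Write $\mathbb H=\{x_n>0\}$, $B_R^+=B_R\cap\mathbb H$, and $\varrho(y)=y_n^{s-1}1_{\mathbb H}(y)$. For $x\in\mathbb H$, let $Q_x=B_{x_n/4}(x)$ and $Q_x^*=B_{x_n/2}(x)$. With $[\cdot]_{\alpha;U}$ the Hölder seminorm on $U$, define for $v\in C^1(\overline{\mathbb H})$

$$[v]_X=[\nabla v]_{\alpha;\mathbb H}+\sup_{x\in\mathbb H}x_n^{\beta-\alpha}[\nabla v]_{\beta;Q_x^*},\qquad \|v\|_X=|v(0)|+\|\nabla v\|_\infty+[v]_X.$$

Let $X$ be the resulting Banach space. We use the same notation for vector-valued functions. Note that

$$|D^2v|\le Mx_n^{\alpha-1}\ \text{ in }\mathbb H\quad\Longrightarrow\quad[v]_X\le CM.\tag{2.1}$$

For the first seminorm, integrate along the polygon with vertices $x$, $x+|x-y|e_n$, $y+|x-y|e_n$, $y$. For functions supported in a fixed ball, $\|v\|_X\le C[v]_X$.

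For right-hand sides, put

$$|g|_x=x_n^{s-\alpha}\Big(\sup_{Q_x}|g|+x_n^\kappa[g]_{\kappa;Q_x}\Big),\qquad\|g\|_Y=\sup_{x\in\mathbb H}|g|_x,\qquad\|g\|_{Y_R}=\sup_{x\in B_R^+}|g|_x.$$

The Banach space $Y_R$ consists of functions on $\bigcup_{x\in B_R^+}Q_x\subset B_{2R}^+$.

The following cancellation plays the role of the transmission condition.

**Lemma 4.** Let $H\in C(\mathbb R^n\setminus\{0\})$ be odd and homogeneous of degree $1-n-2s$. Then $\mathrm{p.v.}\int\varrho(y)H(y-x)\,dy=0$ for every $x\in\mathbb H$.

*Proof.* The principal value equals the absolutely convergent integral $\frac12\int(\varrho(x+z)-\varrho(x-z))H(z)\,dz$. By oddness and homogeneity, $\int H(z',t)\,dz'=c\,t|t|^{-1-2s}$. So it is a multiple of

$$\mathrm{p.v.}\int_0^\infty t^{s-1}\frac{t-1}{|t-1|^{1+2s}}\,dt.$$

The substitution $t\mapsto1/t$ shows that the integrals over $(0,1-\varepsilon)$ and $((1-\varepsilon)^{-1},\infty)$ cancel. The integral over $(1+\varepsilon,(1-\varepsilon)^{-1})$ is $O(\varepsilon^{2-2s})$. ∎

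Let $\mathbb E$ be a finite-dimensional normed space. Call $\Psi$ *admissible* if it is $C^\star$ on $\{(z,p)\in\mathbb R^n\times\mathbb E:|p|<|z|\}$, and is odd and homogeneous of degree $1-n-2s$ jointly in $(z,p)$. Put

$$\|\Psi\|_k=\sup\{|D^i\Psi(z,p)|:\ i\le k,\ |z|=1,\ |p|\le\tfrac12\},$$

where derivatives are normed as multilinear forms.

**Proposition 5.** Let $\Psi$ be admissible, let $j\in C^2(\overline{\mathbb H})$ be bounded with bounded first and second derivatives, and let $R\ge1$. Then

$$\mathcal M(V)(x)=\mathrm{p.v.}\int\varrho(y)j(y)\,\Psi\big(y-x,V(y)-V(x)\big)\,dy$$

defines a $C^\star$ map from $\{V:\overline{\mathbb H}\to\mathbb E,\ \|V\|_X<\frac12\}$ to $Y_R$.

*Proof.* We first show that

$$\|\nabla V\|_\infty\le\tfrac12,\quad[V]_X\le1\quad\Longrightarrow\quad\|\mathcal M(V)\|_{Y_R}\le C\|\Psi\|_2,\tag{2.2}$$

with $C$ independent of $\mathbb E$ and $\Psi$. Assume $\|\Psi\|_2=1$.

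*Step 1: scaling and freezing.* Fix $x_0=(x_0',\delta)\in B_R^+$ and put $\varepsilon=\delta^\alpha$. Replace $V$ by $\delta^{-1}V((x_0',0)+\delta\,\cdot)$ and $j$ by $j((x_0',0)+\delta\,\cdot)$. This replaces $\mathcal M(V)$ by $\delta^s\mathcal M(V)((x_0',0)+\delta\,\cdot)$. We now have

$$\|\nabla V\|_\infty\le\tfrac12,\qquad\|j\|_\infty\le C,\qquad[V]_X+[j]_{\alpha;\mathbb H}+\|\nabla j\|_{C^1}\le C\varepsilon,$$

and must prove $\|\mathcal M(V)\|_{C^\kappa(Q)}\le C\varepsilon$, where $Q=Q_{e_n}$.

Let $S=\nabla V(e_n)$ and $H(z)=\Psi(z,Sz)$. By Lemma 4, $\mathcal M(V)(x)=\mathrm{p.v.}\int\varrho(y)\mathcal E(x,y)\,dy$, where

$$\mathcal E(x,y)=j(y)\Psi(y-x,V(y)-V(x))-j(e_n)H(y-x).$$

Split this integral using $\theta(y-x)$, where $\theta\in C_c^\infty(B_{1/4})$ is even and equals $1$ on $B_{1/8}$.

*Step 2: the far part.* For $x\in Q$ and $|y-x|\ge1/8$,

$$\frac{|V(y)-V(x)-S(y-x)|}{|y-x|}+|\nabla V(x)-S|+|j(y)-j(e_n)|\le C\varepsilon|y-x|^\alpha.$$

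The mean value theorem gives $|\mathcal E|+|\nabla_x\mathcal E|\le C\varepsilon(1+|y|)^{1+\alpha-n-2s}$. This is integrable against $\varrho$, because $\alpha<s$. So the far part is $O(\varepsilon)$ in $C^1(Q)$.

*Step 3: the near part.* Fix $0<|z|<1/4$. On functions of $x\in Q$, use the submultiplicative norm $\|g\|_{(z)}=\sup_Q(|g|+|z||\nabla g|)$. Put

$$q_\pm(x)=\pm(V(x\pm z)-V(x)),\qquad P_\pm=\Psi(z,q_\pm),\qquad D_zg(x)=g(x+z)-g(x-z).$$

Since $\Psi$ is odd, the near part equals $\frac12\int\theta(z)I(x,z)\,dz$, where

$$I=(\varrho j)(x+z)\,(P_+-P_-)+D_z(\varrho j)\,(P_--H(z))+D_z\big(\varrho\,(j-j(e_n))\big)\,H(z).\tag{2.3}$$

We have $|q_\pm|\le|z|/2$ and $|\nabla q_\pm|\le1$. For any two functions $q,\tilde q$ with these bounds, integrating $\partial_p\Psi$ along the segment between them gives

$$\|\Psi(z,q)-\Psi(z,\tilde q)\|_{(z)}\le C|z|^{-n-2s}\|q-\tilde q\|_{(z)}.$$

Since $x\pm z\in Q_{e_n}^*$, we also have

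$$\|q_+-q_-\|_{(z)}\le C\varepsilon|z|^{1+\beta},\qquad\|q_--Sz\|_{(z)}\le C\varepsilon|z|,$$

$$\|D_z(\varrho j)\|_{(z)}\le C|z|,\qquad\|D_z(\varrho\,(j-j(e_n)))\|_{(z)}\le C\varepsilon|z|.$$

Therefore $\|I(\cdot,z)\|_{(z)}\le C\varepsilon|z|^{\kappa-n}$, which is integrable. It follows that

$$|I(x,z)-I(\bar x,z)|\le C\varepsilon|z|^{\kappa-n}\min\{1,|x-\bar x|/|z|\}.$$

The integral of the right side is $C\varepsilon|x-\bar x|^\kappa$. This proves (2.2).

*Step 4: derivatives.* The function

$$\Psi_k(z,p,p_1,\dots,p_k)=\partial_p^k\Psi(z,p)[p_1,\dots,p_k]$$

is admissible for the space $\mathbb E^{k+1}$ with the maximum norm, and $\|\Psi_k\|_2\le C(k+1)^2\|\Psi\|_{k+2}$. Let $\mathcal M_k(V)[V_1,\dots,V_k]$ be the corresponding integral. By (2.2), $\mathcal M_k(V)$ is a bounded $k$-linear map into $Y_R$, and

$$\|\mathcal M_k(V)\|\le C\,2^k(k+1)^2\|\Psi\|_{k+2}.\tag{2.4}$$

Taylor's formula, applied inside the absolutely convergent symmetrized integrals, gives pointwise

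$$\mathcal M_k(V+W)-\mathcal M_k(V)-\mathcal M_{k+1}(V)[W,\cdot]=\int_0^1(1-t)\,\mathcal M_{k+2}(V+tW)[W,W,\cdot]\,dt.$$

By (2.4), the right side has norm $O(\|W\|_X^2)$. Hence $\mathcal M$ is smooth and $D^k\mathcal M=\mathcal M_k$. If $\Psi$ is analytic, the bound in (2.4) is at most $C^{k+1}k!$. ∎

## 3. The linearized problem

For $[v]_X<\infty$ and $x\in\mathbb H$, put

$$Tv(x)=\mathrm{p.v.}\int\varrho(y)(v(y)-v(x))K(y-x)\,dy.$$

By (F3), $Tv=-L(\varrho v)$ in $\mathbb H$. By Lemma 4, $T$ annihilates affine functions. Let $\mathcal B$ be one of the boundary operators

$$\mathcal B_bv=(\partial_nv-b\cdot\nabla'v)|_{x_n=0}\quad(b\in\mathbb R^{n-1}),\qquad\mathcal B_Dv=\nabla'v|_{x_n=0}.$$

We will use a simple compactness property. A sequence with $[v_k]_X$, $v_k(0)$ and $\nabla v_k(0)$ bounded has a subsequence converging in $C^1_{\rm loc}(\overline{\mathbb H})$ to some $v$ with $[v]_X<\infty$. Along it, $Tv_k\to Tv$ pointwise by dominated convergence. Indeed, the symmetrized integrand is $O(|y-x|^{\kappa-n})$ near $x$, and the integrand is $O(\varrho(y)(1+|y|)^{1+\alpha-n-2s})$ elsewhere.

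**Lemma 6.** Suppose $[v]_X<\infty$, $Tv=0$, $\mathcal Bv=0$, $v(0)=0$ and $\nabla v(0)=0$. Then $v=0$.

*Proof. Step 1: tangential second differences vanish.* Fix $e\in\partial\mathbb H$ and let $D(x)=v(x+e)+v(x-e)-2v(x)$. Then $D$ and $\nabla D$ are bounded, $TD=0$ and $\mathcal BD=0$. For $x_n>2|e|$ we have $|D(x)|\le C|e|^{1+\beta}x_n^{\alpha-\beta}$, so $D\to0$ uniformly as $x_n\to\infty$.

Suppose $m=\sup D>0$. Translate tangentially along a maximizing sequence and pass to a limit of $m-D$. We obtain $W\ge0$ with $TW=0$ and $\mathcal BW=0$, which tends to $m$ as $x_n\to\infty$ and vanishes at some point $te_n$, $t\ge0$.

At an interior zero we would have $TW>0$. So $W>0$ in $\mathbb H$ and $W(0)=0$. If $\mathcal B=\mathcal B_D$, this is impossible, since then $D=0$ and $W=m$ on $\partial\mathbb H$.

Let $\mathcal B=\mathcal B_b$. By (F3), for large $M$ the function

$$\psi(y)=(1-|y-e_n|^2)_+^s+M1_{B_1(4e_n)}(y)$$

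satisfies $L\psi<0$ in $B_1(e_n)$. For small $c>0$, the function $g=\varrho W-c\psi$ is nonnegative outside $B_1(e_n)$. It is lower semicontinuous on the closure of this ball and satisfies $Lg>0$ inside. So $g$ cannot have a negative minimum, and $g\ge0$.

This gives $W(te_n)\ge ct$ for $0<t<1$, so $\partial_nW(0)>0$. But $\nabla'W(0)=0$, contradicting $\mathcal B_bW=0$. Thus $D\le0$. The same argument applies to $-v$, so $D=0$.

*Step 2: one dimension.* By Step 1, $v=a(x_n)+p(x_n)\cdot x'$. Since $\partial_nv$ is globally $\alpha$-Hölder, $p$ is constant, and so $p=0$. Moreover $|a(t)|+t|a'(t)|\le Ct^{1+\alpha}$.

The function $g=\partial_n(\varrho v)$ vanishes outside $\mathbb H$. In $\mathbb H$ it satisfies $|g|\le Cx_n^{s+\alpha-1}$ and $Lg=0$, and it is smooth there by (F1). For $\varepsilon>0$, consider

$$\varepsilon\big(\varrho+(x_n)_+^s\big)\pm g.$$

These functions depend only on $x_n$, are $L$-harmonic in $\mathbb H$, and are positive for small and for large $x_n>0$. They cannot attain a negative minimum, so they are nonnegative. Letting $\varepsilon\to0$ gives $g=0$, hence $v=0$. ∎

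Let $X_0=\{v\in X:\operatorname{supp}v\subset\overline{B_1}\}$ and $Z=C^\alpha(\overline{B_2}\cap\partial\mathbb H)$.

**Proposition 7.** There are $R\ge4$ and $C_0$ such that

$$\|v\|_X\le C_0\big(\|Tv\|_{Y_R}+\|\mathcal Bv\|_Z\big)\qquad\text{for all }v\in X_0.$$

*Proof.* We first prove that, whenever $[v]_X<\infty$,

$$[v]_X\le C\big(\|Tv\|_Y+[\mathcal Bv]_{\alpha;\partial\mathbb H}\big).\tag{3.1}$$

For $a\in\partial\mathbb H$, let $\ell_a$ be the first-order Taylor polynomial of $v$ at $a$. Put

$$N(v)=\sup_{a\in\partial\mathbb H,\ y\in\mathbb H}\frac{|v(y)-\ell_a(y)|}{|y-a|^{1+\alpha}}\le[v]_X.$$

All these seminorms are unchanged by adding affine functions, and by $v\mapsto t^{-1-\alpha}v(a+t\,\cdot)$.

Let $M=N(v)+\|Tv\|_Y$, and fix $x\in\mathbb H$. Rescale so that $x$ becomes $e_n$, and apply (F1) to $\varrho\,(v-\ell_0)$ on $B_{3/4}(e_n)$. Scaling back gives

$$|\nabla v(x)-\nabla v(x',0)|+x_n^\beta[\nabla v]_{\beta;Q_x^*}\le CMx_n^\alpha.$$

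Comparing $\ell_a$ and $\ell_{\bar a}$ on a half-ball of radius $|a-\bar a|$ gives $|\nabla v(a)-\nabla v(\bar a)|\le CM|a-\bar a|^\alpha$ on $\partial\mathbb H$.

Now let $x_n\ge y_n$. If $y\in Q_x^*$, estimate $\nabla v(x)-\nabla v(y)$ by the bound on $Q_x^*$. Otherwise pass through $(x',0)$ and $(y',0)$. We obtain

$$[v]_X\le C(N(v)+\|Tv\|_Y).\tag{3.2}$$

If (3.1) fails, there are therefore $v_k$ with $N(v_k)=1$ and $\|Tv_k\|_Y+[\mathcal Bv_k]_\alpha\to0$. By the invariances, we may assume $v_k(0)=0$, $\nabla v_k(0)=0$, and $|v_k(y_k)|\ge1/2$ for some $|y_k|=1$. By (3.2) and compactness, a subsequence converges to a nonzero $v$ satisfying the hypotheses of Lemma 6. This contradiction proves (3.1).

Finally, let $v\in X_0$. Then $\|v\|_X\le C[v]_X$ and $[\mathcal Bv]_{\alpha;\partial\mathbb H}\le C\|\mathcal Bv\|_Z$. For $|x|\ge R\ge4$, the integral defining $Tv$ on $Q_x$ is nonsingular, and $|Tv|_x\le CR^{-n-s-\alpha}\|v\|_X$. For large $R$ this contribution to (3.1) can be absorbed. ∎

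## 4. Regularity of families of solutions

The next lemma replaces the implicit function theorem. It needs neither surjectivity of the linearization nor continuity of the given family.

**Lemma 8.** Let $\mathcal X,\mathcal Y$ be Banach spaces, $P\subset\mathbb R^m$ open, and $\mathcal U\subset\mathcal X$ open and convex. Let $G\in C^\star(P\times\mathcal U,\mathcal Y)$. Suppose that there are a bounded linear map $\Lambda$ and $c>0$ with

$$\|\Lambda v\|\ge2c\|v\|\ \text{ on }\mathcal X,\qquad\|D_vG-\Lambda\|\le c\ \text{ on }P\times\mathcal U.$$

Then every map $v:P\to\mathcal U$ with $G(\mu,v(\mu))\equiv0$ is of class $C^\star$.

*Proof.* By convexity, $\|G(\mu,v_1)-G(\mu,v_2)\|\ge c\|v_1-v_2\|$. Hence

$$c\|v(\mu)-v(\mu_0)\|\le\|G(\mu,v(\mu_0))-G(\mu_0,v(\mu_0))\|=O(|\mu-\mu_0|).$$

Put $A(\mu)=D_vG(\mu,v(\mu))$, which is bounded below by $c$. Taylor's formula gives

$$A(\mu)\,\frac{v(\mu+te_i)-v(\mu)}t\longrightarrow-\partial_{\mu_i}G(\mu,v(\mu))\qquad(t\to0).$$

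So the difference quotients are Cauchy, $\partial_iv$ exists, and $A\,\partial_iv=-\partial_{\mu_i}G(\cdot,v)$.

We claim that if $A$ and $y$ are $C^k$ and $A\xi=y$, then $\xi$ is $C^k$. For $k=0$, this follows from

$$A(\mu)(\xi(\mu)-\xi(\mu_0))=y(\mu)-y(\mu_0)-(A(\mu)-A(\mu_0))\xi(\mu_0).$$

For $k\ge1$, difference quotients give $A\,\partial_i\xi=\partial_iy-(\partial_iA)\xi$, and the claim follows by induction. Thus $v\in C^k$ implies $v\in C^{k+1}$, and $v$ is smooth.

Now let $G$ be analytic. Locally uniformly in $\mu$, we have $\|D^lG(\mu,v(\mu))\|\le M^l\,l!$ for $l\ge1$. For $|e|=1$, let $v_k$ be the $k$-th Taylor coefficient of $t\mapsto v(\mu+te)$. As formal power series,

$$\sum_{l\ge1}\frac1{l!}\,D^lG\Big[\Big(te,\sum_{i\ge1}v_it^i\Big)^{\otimes l}\Big]=0.$$

The coefficient of $t^k$ expresses $Av_k$ in terms of $v_1,\dots,v_{k-1}$. By induction $\|v_k\|\le a_k$, where $a(t)=\sum_{k\ge1}a_kt^k$ solves

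$$c\,a=Mt+\sum_{l\ge2}M^l(t+a)^l.$$

By the scalar analytic implicit function theorem, $a_k\le C^{k+1}$. This bound is uniform in $e$ and locally uniform in $\mu$, so $v$ is analytic. ∎

## 5. The hodograph transform

Assume that $\Omega=\{x_n>\gamma(x')\}$ near $0$, where $\gamma\in C^{1,\alpha_0}$, $\gamma(0)=0$ and $\nabla\gamma(0)=0$. Define

$$\Phi(z,p)=\int_0^pK(z+\tau e_n)\,d\tau,\qquad\mathcal N(w)(x)=\mathrm{p.v.}\int\varrho(y)\,\Phi(y-x,w(y)-w(x))\,dy.$$

**Lemma 9.** Let $u\in L^1_{2s}$ be continuous and satisfy (1.1) near $0$, with $(u/d^s)(0)=1$. Fix $R\ge4$. For all small $r>0$ there are $w_r\in X\cap C^2(\mathbb H)$, supported in $B_{6R}$, and $f_r\in C^\star(B_{4R}\times\mathbb R)$ with the following properties.

(a) $|D^2w_r|\le Cr^\alpha x_n^{\alpha-1}$, and $f_r\to0$ in $C^2_{\rm loc}$ as $r\to0$.

(b) For $|x'|\le2$ we have $w_r(x',0)=\gamma(rx')/r$, and

$$\Big(\frac u{d^s}\Big)^{1/s}(rx',\gamma(rx'))=\frac{\sqrt{1+|\nabla'w_r|^2}}{1+\partial_nw_r}(x',0).$$

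(c) $\mathcal N(w_r)(x)=f_r(x+w_r(x)e_n,\,x_n^s)$ for $x\in B_{3R}^+$.

*Proof.* By (F4), we may cut off $u$ away from $0$ and assume that it is bounded.

*Step 1: estimates for $u^{1/s}$.* Let $a\in\partial\Omega$ be near $0$, and put $\nu=\nu(a)$ and $c=(u/d^s)(a)$. Near $0$ we have $|d(x)-((x-a)\cdot\nu)_+|\le C|x-a|^{1+\alpha_0}$. With (F2) and $\alpha=s\alpha_0$, this gives

$$|u(x)-c\,((x-a)\cdot\nu)_+^s|\le C|x-a|^{s+\alpha}.\tag{5.1}$$

Since $u$ is bounded, (5.1) holds on all of $\mathbb R^n$.

Let $x_0\in\Omega$ be near $0$, let $\delta=d(x_0)$, and let $a$ be a nearest boundary point, so that $x_0=a+\delta\nu$. The function $U(x)=\delta^{-s}u(a+\delta x)$ solves $LU=\delta^sf(a+\delta x,\delta^sU)$ in $B_1(\nu)$. By (5.1), $U-c(x\cdot\nu)_+^s$ is $O(\delta^\alpha)$ in $L^1_{2s}$ and in $L^\infty(B_1(\nu))$.

Iterating (F1) shows that $U$ is smooth in $B_1(\nu)$ and uniformly bounded in $C^3(B_{3/4}(\nu))$. So $LU=O(\delta^s)$ in that space. By (F1) and (F3),

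$$\|U-c(x\cdot\nu)_+^s\|_{C^2(B_{1/2}(\nu))}\le C\delta^\alpha.$$

Hence $\phi=u^{1/s}$ satisfies

$$|\nabla\phi(x_0)-c^{1/s}\nu|+\delta\,|D^2\phi(x_0)|\le C\delta^\alpha.$$

Near $0$, therefore, $\phi$ is comparable to $d$, and $\nabla\phi$ extends continuously to $\overline\Omega$ with boundary values $(u/d^s)^{1/s}\nu$. In particular $\nabla\phi(0)=e_n$.

*Step 2: the transform.* On a small closed half-ball, define $w$ by

$$\phi(x+w(x)e_n)=x_n,\qquad x+w(x)e_n\in\overline\Omega.$$

Then $w(x',0)=\gamma(x')$, and implicit differentiation gives

$$\nabla\phi(x+we_n)=\frac{(-\nabla'w,1)}{1+\partial_nw},\qquad|D^2w|\le Cx_n^{\alpha-1}.$$

So $w$ is $C^{1,\alpha}$ up to the boundary, with $w(0)=0$ and $\nabla w(0)=0$. Choose $\zeta\in C_c^\infty(B_{6R})$ equal to $1$ on $B_{5R}$, and put $w_r(x)=\zeta(x)w(rx)/r$. This gives (b) and the first part of (a).

Define $\tilde u$ by $\tilde u(y+w_r(y)e_n)=y_n^s$ for $y\in\overline{\mathbb H}$, and $\tilde u=0$ below the graph of $w_r(\cdot,0)$. For small $r$, it coincides in $B_{4R}$ with $u_r=r^{-s}u(r\,\cdot)$. Both functions tend to $(x_n)_+^s$ in $L^1_{2s}$; for $u_r$, use (5.1) with $a=0$. Put

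$$s\,f_r(\xi,t)=r^sf(r\xi,r^st)+L(\tilde u-u_r)(\xi).$$

By (F4), $f_r$ is $C^\star$ and satisfies (a). Moreover $L\tilde u=sf_r(\cdot,\tilde u)$ in $B_{4R}\cap\{\tilde u>0\}$.

*Step 3: the equation.* Fix $x\in B_{3R}^+$. Put $\xi=x+w_r(x)e_n$ and $P(\eta)=(\eta_n-w_r(x))_+^s$. Then $P(\xi)=\tilde u(\xi)$ and $LP(\xi)=0$. Also

$$(P-\tilde u)(\eta)=s\int_0^\infty t^{s-1}\big(1_{\{\eta_n>t+w_r(x)\}}-1_{\{\eta_n>t+w_r(\eta',t)\}}\big)\,dt.$$

Let $K_\varepsilon=K1_{\{|z|>\varepsilon\}}$, and define $\Phi_\varepsilon$ from $K_\varepsilon$ as $\Phi$ was defined from $K$. Integrating first in $\eta_n$ and writing $y=(\eta',t)$, we get

$$\int(P-\tilde u)(\eta)K_\varepsilon(\eta-\xi)\,d\eta=s\int\varrho(y)\,\Phi_\varepsilon(y-x,w_r(y)-w_r(x))\,dy.$$

The left side tends to $L\tilde u(\xi)$ as $\varepsilon\to0$. On the right, $\Phi_\varepsilon$ is odd, and $|\partial_p\Phi_\varepsilon|\le C|z|^{-n-2s}$ for $|p|\le|z|/2$. So after symmetrizing in $z=y-x$, the integrand is $O(|z|^{2-n-2s})$ near $z=0$, uniformly in $\varepsilon$. By dominated convergence the right side tends to $s\mathcal N(w_r)(x)$. This proves (c). ∎

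## 6. Proof of Theorem 1

Fix a free boundary point. Translate and rotate to the setting of Section 5, and divide $u$ by a constant so that $h(0,e_n)=1$. Put

$$\mathfrak b(\xi,p)=\sqrt{1+|p|^2}\;h\Big(\xi,\frac{(-p,1)}{\sqrt{1+|p|^2}}\Big)^{-1/s}-1,\qquad b=\nabla_p\mathfrak b(0,0).$$

Take $R$ and $C_0$ from Proposition 7 for $\mathcal B_b$, and then take $w_r,f_r$ from Lemma 9. By Lemma 9(b), condition (1.2) becomes

$$\partial_nw_r=\mathfrak b\big(r(x+w_re_n),\nabla'w_r\big)\quad\text{on }\overline{B_2}\cap\partial\mathbb H.\tag{6.1}$$

**Step 1: localized translations.** Fix $\chi\in C_c^\infty(B_1)$ with $\chi(0)=1$. For small $\mu\in\mathbb R^{n-1}$, let

$$\Theta_\mu(x)=x+\chi(x)(\mu,0).$$

This diffeomorphism preserves $x_n$, is the identity outside $B_1$, and has Jacobian $1+\mu\cdot\nabla'\chi$. Write $\nabla^\mu w=(D\Theta_\mu)^{-T}\nabla w$. Define $G=(G_0-G_1,\,G_2)$ by

$$\begin{aligned}
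G_0(\mu,w)(x)&=\mathrm{p.v.}\int\varrho(y)\,(1+\mu\cdot\nabla'\chi(y))\,\Phi\big(\Theta_\mu y-\Theta_\mu x,\,w(y)-w(x)\big)\,dy,\\
G_1(\mu,w)(x)&=f_r\big(\Theta_\mu x+w(x)e_n,\,x_n^s\big),\\
G_2(\mu,w)&=\Big[(\nabla^\mu w)_n-\mathfrak b\big(r(\Theta_\mu+we_n),(\nabla^\mu w)'\big)\Big]\Big|_{x_n=0}.
\end{aligned}$$

Evaluate Lemma 9(c) and (6.1) at $\Theta_\mu x$, and substitute $y\mapsto\Theta_\mu y$ in the integral. This gives

$$G(\mu,w_r\circ\Theta_\mu)=0\quad\text{in }Y_R\times Z.\tag{6.2}$$

The substitution does not affect the principal value. Indeed, the set $\{y:|\Theta_\mu y-\Theta_\mu x|<\varepsilon\}$ differs from an ellipsoid centred at $x$ by a set of measure $O(\varepsilon^{n+1})$, on which the integrand is $O(\varepsilon^{1-n-2s})$. Centred ellipsoids and balls give the same limit, because the even part of the integrand is integrable.

**Step 2: $G$ is a $C^\star$ map into $Y_R\times Z$.** We check this on a neighbourhood of $(0,0)\in\mathbb R^{n-1}\times X$ that is independent of small $r$.

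For $G_0$, apply Proposition 5 with $\mathbb E=\mathbb R^n$ and

$$V=(\chi\mu,w),\qquad\Psi(z,p)=\int_0^{p_n}K\big(z+(p',\tau)\big)\,d\tau,\qquad j\in\{1,\partial_1\chi,\dots,\partial_{n-1}\chi\}.$$

This $\Psi$ is admissible because $K$ is even. We also obtain $D_wG_0(0,0)=T$.

The maps $G_2$ and $G_1$ are compositions in the Banach algebras $Z$ and

$$\mathcal A=\{g\in C^1(B_{2R}^+):\ \sup(|g|+x_n|\nabla g|)<\infty\},$$

respectively. Note that $x_n^s\in\mathcal A$, and that restriction maps $X\to\mathcal A\to Y_R$ boundedly. In either algebra, $\|F\circ g\|\le C\|F\|_{C^1}(1+\|g\|)$, where the $C^1$ norm is taken on a convex set containing the values of $g$. Applied to the derivatives of $F$, together with Taylor's formula, this shows that $g\mapsto F\circ g$ is $C^\star$ when $F$ is.

Hence $G_1$ and $G_2$ are $C^\star$. By Lemma 9(a), $D_wG_1\to0$ uniformly as $r\to0$. The map $G_2$ is jointly smooth in $(r,\mu,w)$, and its $w$-derivative at $(0,0,0)$ is $\mathcal B_b$.

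**Step 3: conclusion.** Put $\Lambda=(T,\mathcal B_b)$. By Step 2, there is $\varepsilon_0>0$ such that, for all small $r$,

$$\|D_wG(\mu,w)-\Lambda\|\le\frac1{2C_0}\qquad\text{whenever }|\mu|<\varepsilon_0,\ \|w\|_X<\varepsilon_0.$$

Since $\Theta_\mu$ preserves $x_n$, Lemma 9(a) and (2.1) give $\|w_r\circ\Theta_\mu\|_X\le Cr^\alpha$, uniformly in $\mu$. Fix $r$ so small that this is less than $\varepsilon_0$. Then

$$v(\mu)=w_r\circ\Theta_\mu-w_r$$

lies in the open convex set $\mathcal U=\{v\in X_0:\|w_r+v\|_X<\varepsilon_0\}$.

By (6.2) and Proposition 7, Lemma 8 applies to $(\mu,v)\mapsto G(\mu,w_r+v)$. So $\mu\mapsto v(\mu)\in X_0$ is $C^\star$. Evaluation at $0$ is a bounded linear functional, and $v(\mu)(0)=\gamma(r\mu)/r$. Hence $\gamma$ is $C^\star$ near $0$. ∎

## 7. Proof of Theorem 2

Use the coordinates of Section 5. By (F4), we may cut off $v$ and assume $v\in C_c^1(\mathbb R^n)$. Near $0$, the function $\partial_iv$ vanishes outside $\Omega$ and solves $L\partial_iv=\partial_if$ in $\Omega$. By (F2), $q=\nabla v/d^s$ is continuous up to $\partial\Omega$.

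At a boundary point $\xi$, the gradients of $t^{-1-s}v(\xi+t\,\cdot)$ converge locally uniformly to $q(\xi)(x\cdot\nu)_+^s$ as $t\to0$. The limit is curl free, so $q(\xi)=c(\xi)\nu(\xi)$ for a scalar $c(\xi)$. The growth hypothesis gives $c(0)>0$, and we normalize $c(0)=1$.

Put $u^n=\partial_nv$, and $u^i=\partial_nv+\partial_iv$ for $i<n$. Each of these satisfies the hypotheses of Lemma 9. On $\partial\Omega$ we have $u^i/d^s=(1-\partial_i\gamma)\,u^n/d^s$.

Take $R$ from Proposition 7 for $\mathcal B_D$, and let $w_r^1,\dots,w_r^n$ be the transforms from Lemma 9. Each solves an equation of the form (c). By (b), for $i<n$ they satisfy on $\overline{B_2}\cap\partial\mathbb H$

$$\nabla'(w_r^i-w_r^n)=0,\qquad(1+\partial_nw_r^i)(1-\partial_iw_r^n)^{1/s}-(1+\partial_nw_r^n)=0.\tag{7.1}$$

Linearizing $\mathcal N$ and (7.1) at $0$ gives the operator $\Lambda$ with components

$$Tv^k\quad(k\le n),\qquad\mathcal B_D(v^i-v^n),\qquad\big(\partial_n(v^i-v^n)-s^{-1}\partial_iv^n\big)\big|_{x_n=0}\quad(i<n).$$

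This operator is bounded below on $X_0^n$. Indeed, Proposition 7 first bounds $\|v^i-v^n\|_X$. The last components then bound $\|\mathcal B_Dv^n\|_Z$. A second application of Proposition 7 bounds $\|v^n\|_X$.

Now define $G$ as in Section 6. It has one component $G_0-G_1$ for each $k$, and its boundary components are the left sides of (7.1) with $\nabla$ replaced by $\nabla^\mu$. Steps 1–3 of Section 6 apply to the family $v^k(\mu)=w_r^k\circ\Theta_\mu-w_r^k$. Hence $v^n(\mu)(0)=\gamma(r\mu)/r$ is analytic. ∎

To apply Theorem 2 to the obstacle problem, we need $f=-L\varphi$ to be analytic where $\varphi\in L^1_{2s}$ is. Suppose $\varphi$ is analytic in a ball around $0$. Take $\chi$ smooth, compactly supported in that ball, and equal to $1$ near $0$. For small $\mu\in\mathbb R^n$,

$$L\varphi(\mu)=\mathrm{p.v.}\int\big(\varphi(\mu)-\varphi(y+\chi(y)\mu)\big)\,K\big(y+(\chi(y)-1)\mu\big)\,(1+\mu\cdot\nabla\chi(y))\,dy.$$

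The integrand extends holomorphically to small complex $\mu$, and the principal value converges uniformly. So $L\varphi$ is analytic near $0$.

## 8. Proof of Theorem 3

After a rotation, $E=\{\xi_{n+1}<\gamma(\xi_1,\dots,\xi_n)\}$ near $0$, with $\gamma(0)=0$ and $\nabla\gamma(0)=0$. We may assume $\sigma<\beta<1$. Put $2s=1+\sigma$ and $\kappa=\beta-\sigma=1+\beta-2s$. In this section,

$$X=C^{1,\beta}(\mathbb R^n),\qquad X_0=\{v\in X:\operatorname{supp}v\subset\overline{B_1}\},\qquad Y_R=C^\kappa(\overline{B_R}),$$

and $\Phi(z,p)=\int_0^pJ(z,\tau)\,d\tau$. This $\Phi$ is odd and homogeneous of degree $1-n-2s$.

**The linear estimate.** Let $L$ be the operator on $\mathbb R^n$ with kernel $K(z)=J(z,0)$. For $v\in X_0$ and $R\ge4$, (F1) applied to $v(R\,\cdot)$ gives

$$[\nabla v]_\beta\le C\big(\|Lv\|_{Y_R}+R^{-1-\beta}\|v\|_\infty\big),$$

with $C$ independent of $R$. Since $\|v\|_X\le C[\nabla v]_\beta$ on $X_0$, we can fix $R$ so that $\|v\|_X\le C_0\|Lv\|_{Y_R}$ on $X_0$.

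**The equation.** Let $w_r(x)=\zeta(x)\gamma(rx)/r$, with $\zeta$ as in Section 5. Then $\|w_r\|_X\le Cr^\beta$. For small $r$, the subgraph $E_r$ of $w_r$ coincides with $E/r$ in the ball $B_{4R}\subset\mathbb R^{n+1}$. Both sets converge in $L^1_{\rm loc}$ to the lower half-space. Hence $\mathcal H_{E_r}=-2f_r$ on $\partial E_r\cap B_{4R}$, where

$$f_r(\xi)=-\tfrac12r^\sigma f(r\xi)+\int(1_{E_r}-1_{E/r})(\eta)\,J(\eta-\xi)\,d\eta.$$

As in (F4), $f_r$ is analytic in $B_{4R}$ and tends to $0$ in $C^2_{\rm loc}$.

The half-space $\{\eta_{n+1}<w_r(x)\}$ has zero nonlocal mean curvature. Subtract it and integrate in $\eta_{n+1}$, as in Step 3 of Lemma 9. This gives the usual graph form of the equation (compare [BFV]):

$$\mathrm{p.v.}\int_{\mathbb R^n}\Phi(y-x,w_r(y)-w_r(x))\,dy=f_r(x,w_r(x)),\qquad|x|\le R.\tag{8.1}$$

**Analytic dependence.** Proposition 5 holds for the present spaces with $\varrho$ replaced by $1$. To verify (2.2), split the integral with $\theta(y-x)$, without rescaling or subtracting $H$.

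In the far part, the integrand and its $x$-gradient are $O(|y-x|^{-n-\sigma})$, which is integrable. In the near part, (2.3) becomes

$$I=j(x+z)(P_+-P_-)+(D_zj)\,P_-.$$

Here $\|P_-\|_{(z)}\le C|z|^{1-n-2s}$. The bounds of Step 3 give $\|I\|_{(z)}\le C|z|^{\kappa-n}$, with suprema now taken over $\mathbb R^n$. This proves (2.2), and Step 4 is unchanged.

**Conclusion.** For small $\mu\in\mathbb R^n$, let $\Theta_\mu x=x+\chi(x)\mu$, with $\chi$ as in Section 6. Put

$$G(\mu,w)(x)=\mathrm{p.v.}\int(1+\mu\cdot\nabla\chi(y))\,\Phi\big(\Theta_\mu y-\Theta_\mu x,\,w(y)-w(x)\big)\,dy-f_r(\Theta_\mu x,w(x)).$$

The integral is analytic in $(\mu,w)$ with values in $Y_R$: take $V=(\chi\mu,w)$ and $\Psi(z,(p',p_{n+1}))=\Phi(z+p',p_{n+1})$. Its $w$-derivative at $(0,0)$ is $-L$. The second term is an analytic composition in the algebra $Y_R$, and its $w$-derivative tends to $0$ with $r$.

Thus there is $\varepsilon_0>0$ such that $\|D_wG+L\|\le1/(2C_0)$ for $|\mu|<\varepsilon_0$, $\|w\|_X<\varepsilon_0$ and all small $r$. Fix $r$ so small that also $\|w_r\circ\Theta_\mu\|_X\le Cr^\beta<\varepsilon_0$.

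Changing variables in (8.1), as in (6.2), gives $G(\mu,w_r\circ\Theta_\mu)=0$. By Lemma 8, the map $\mu\mapsto w_r\circ\Theta_\mu-w_r\in X_0$ is analytic. Its value at $x=0$ is $\gamma(r\mu)/r$, so $\gamma$ is analytic near $0$. ∎
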